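# It is consistent that SOP₂ characterizes maximality in Keisler's order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Malliaris and Shelah proved that every theory with SOP₂ is maximal in Keisler's order, and conjectured the converse. We prove that the converse is consistent with ZFC, relative to ZF + AD. In a forcing extension of $L(\mathbb R)$, a single regular ultrafilter on $\omega_1$ saturates exactly the NSOP₂ theories. In particular, it is good for equality but not good.

## 1. Introduction

Theories are complete and countable. A regular ultrafilter $U$ on $\lambda$ *saturates* $T$ if $M^\lambda/U$ is $\lambda^+$-saturated for some, equivalently every, $M\models T$. It is *good* exactly when it saturates every theory. Keisler [K] defined $T_0\trianglelefteq T_1$ to mean that every regular ultrafilter saturating $T_1$ saturates $T_0$. Thus $T$ is maximal when only good ultrafilters saturate it. The problem of characterizing the maximal theories goes back to that 1967 paper.

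A theory has SOP₂ if there are instances $\varphi(x,a_\eta)$, for $\eta\in2^{<\omega}$, that are consistent along branches and inconsistent on incomparable pairs. Otherwise it is NSOP₂.

**Previous results.**

- Shelah proved that the strict order property [S1], and later SOP₃ [S2], imply maximality. Malliaris and Shelah [MS1] proved that SOP₂ implies maximality and conjectured the converse. By Mutchnik [Mu] and Chernikov [C], SOP₁, SOP₂ and SOP₃ coincide for theories.
- Low simple theories are non-maximal in ZFC (Ulrich [U2]). All simple theories are non-maximal if there is a supercompact cardinal (Malliaris and Shelah [MS2]).
- Under instances of GCH, NSOP₂ theories are non-maximal in the interpretability order $\trianglelefteq^*$ (Džamonja and Shelah [DS], Shelah and Usvyatsov [SU]). This is weaker than non-maximality in Keisler's order, because the models constructed are not ultrapowers.

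To my knowledge, no non-simple theory was known to be non-maximal in any model of set theory. The least non-simple theory is $T^*_{\rm feq}$, the generic theory of parametrized equivalence relations. It is saturated exactly by the ultrafilters that are *good for equality* [Ma, MS1]. Whether these must be good is recorded as open in [MS3].

**Theorem 1.1.** *Assume AD holds in $L(\mathbb R)$. Some forcing extension of $L(\mathbb R)$ satisfies ZFC and contains a regular ultrafilter $U$ on $\omega_1$ such that, for every theory $T$,*
$$U\text{ saturates }T\iff T\text{ is NSOP}_2 .$$

**Corollary 1.2.** *If ZF + AD is consistent, then so is ZFC together with both of the following statements.*

1. *A theory is maximal in Keisler's order if and only if it has SOP₂.*
2. *Some regular ultrafilter on $\omega_1$ is good for equality but not good.*

So, granting Con(ZF + AD), ZFC cannot refute the Malliaris–Shelah conjecture and cannot prove that $T^*_{\rm feq}$ is maximal. I do not prove the conjecture in ZFC, and I do not know whether the determinacy hypothesis is needed.

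**Method.** Our use of small models resembles Ulrich's idea [U1] of replacing ultrapowers by nonstandard extensions of countable transitive models of set theory. In that setting, failure of goodness appears as a chain with no upper bound in a pseudofinite tree. Ulrich uses this to remove ultrafilters from the problem. We go in the other direction and assemble an ultrafilter from small models, each carrying a filter and such a chain.

Sections 3 and 4 show how to realize one NSOP₂ type without bounding the chain, a strategy also used in [DS]. The main obstacle is that a union of $\omega_1$ filters can force a bound that none of them forces alone. Sections 5–7 overcome this by stretching the small models with generic iterations. The forcing is a variation of Woodin's $\mathbb P_{\max}$ [W, L], with histories as in Shelah and Zapletal [SZ].

## 2. Quoted results

**Fact 2.1** ([MS1]). *A regular ultrafilter that saturates a theory with SOP₂ is good.*

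**Fact 2.2** ([Mu, KR]). *Let $\mathcal N\prec\mathcal M'\prec\mathcal M$ be models of an NSOP₂ theory. Suppose $\operatorname{tp}(\mathcal M/\mathcal Nb)$ is finitely satisfiable in $\mathcal N$, and $\varphi(b,e^*)$ holds with $e^*\in\mathcal M$. If $e\equiv_{\mathcal N}e^*$ and $\operatorname{tp}(e/\mathcal M')$ is finitely satisfiable in $\mathcal N$, then $\operatorname{tp}(b/\mathcal M')\cup\{\varphi(y,e)\}$ is consistent.*

Indeed, the theory is NSOP₁ by [Mu]. Choose $b'$ with $b'e\equiv_{\mathcal N}be^*$. Finite satisfiability implies Kim-independence, which is symmetric [KR]. So each of the pairs $(b,\mathcal M')$, $(b',e)$ and $(\mathcal M',e)$ is Kim-independent over $\mathcal N$, and the independence theorem of [KR] applies.

A *pair* $(M,I)$ consists of a countable transitive model $M$ of ZFC + $\diamondsuit$ and a normal ideal $I\in M$ on $\omega_1^M$. Ideals are proper and contain the countable sets. An *iteration* repeatedly takes generic ultrapowers by the image of $I$, with direct limits at limit stages. The pair is *iterable* if all its iterations of length at most $\omega_1$ are well-founded. For an iteration map $j$, we write $j(M)$ for the last model. HC denotes the hereditarily countable sets.

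**Fact 2.3** (Woodin; see [W, L]). *Assume AD and $V=L(\mathbb R)$. For every $Y\subseteq\mathrm{HC}$ and $z\in\mathrm{HC}$ there is an iterable pair $(N,J)$ such that:*

- *$z\in\mathrm{HC}^N$ and $Y\cap\mathrm{HC}^N\in N$;*
- *$(\mathrm{HC}^N,\in,Y\cap\mathrm{HC}^N)\prec(\mathrm{HC},\in,Y)$;*
- *$j(Y\cap\mathrm{HC}^N)=Y\cap\mathrm{HC}^{j(N)}$ for every countable iteration $j$.*

This is usually stated without $\diamondsuit$, but the standard proof supplies it. One reduces to the case where the elementary diagram of $(\mathrm{HC},\in,Y)$ is Suslin and co-Suslin. One takes an inner model of ZFC containing the two trees and a real coding $z$, with a measurable cardinal below $\omega_1^V$. Lévy collapsing that cardinal to $\omega_1$ gives a normal precipitous ideal [JMMP] and also gives $\diamondsuit$. Then $N$ is a rank initial segment of the extension, of inaccessible height below $\omega_1^V$.

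## 3. Safe bases

Sections 3–5 take place in ZFC. Fix a normal ideal $I$ on $\omega_1$. Sets in the dual filter are *large*, and sets outside $I$ are *positive*. A set $E\subseteq[\omega_1]^{<\omega}$ is *positive* if every large set has a subset belonging to $E$.

Write $\Omega$ for $\omega_1$ in its role as the index set of the ultrafilter, and $[\psi]$ for $\{x\in\Omega:\psi\text{ holds at }x\}$. Fix functions $t_\gamma:\Omega\to2^{<\omega}$ for $\gamma<\omega_1$. Put
$$R_{\gamma\delta}=[t_\gamma\subseteq t_\delta],\qquad W_{\gamma\delta}=[t_\gamma\text{ and }t_\delta\text{ are incomparable}].$$
Then $W$ is symmetric, and
$$W_{\gamma\delta}\cap R_{\delta\eta}\subseteq W_{\gamma\eta}.\tag{1}$$

A *code of width* $w<\omega$ is a map $P:[\omega_1]^{<\omega}\to\mathcal P(\Omega)$ such that
$$P(s)=\bigcup\{P(v):v\subseteq s,\ |v|\le w\}.$$
The same formula defines $P(s)$ for infinite $s$. Subsets of $\Omega$ are identified with constant codes. Order, meets and joins are pointwise. For $v\subseteq\omega_1$ put $P^v(s)=P(v\cup s)$. This is a code of the same width, and $P\le P^v$.

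A code is *null* if there is a large $C$ such that $P(s)$ is countable for every finite, equivalently countable, $s\subseteq C$. So a non-null code has witnesses $s$ inside every large set. A join of two null codes is null.

Write $s_{>u}$ for the part of $s$ above all elements of $u$, so that $s_{>\emptyset}=s$. For codes of a common width, put
$$\Big(\sum_{\gamma\in S}P_\gamma\Big)(s)=\bigcup_{\gamma\in S\cap s}P_\gamma(s_{>\{\gamma\}}).$$

**Lemma 3.1.**

(a) *The code $\sum_{\gamma\in S}P_\gamma$ is non-null if and only if $P_\gamma$ is non-null for a positive set of $\gamma\in S$.*

(b) *Let $M\subseteq M'$ be transitive models of ZFC with the same $\omega_1$ and with normal ideals $I,I'$ such that $I=I'\cap M$. Then positivity and nullity are absolute between them.*

*Proof.* Part (a) follows by taking a diagonal intersection. In the same way, $E\subseteq[\omega_1]^{r+1}$ is positive exactly when, for positively many $\gamma$, the set of $s$ above $\gamma$ with $\{\gamma\}\cup s\in E$ is positive. Induction on $r$ and countable completeness give (b). ∎

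A *base* is a set $F$ of at most $\aleph_1$ non-null codes that is closed under $\wedge$ and contains $R_{\gamma\delta}$ for all $\gamma\le\delta$. Write $F\vdash Q$ if $P\le Q$ for some $P\in F$.

**Definition 3.2.** A base $F$ is *safe* if, for every uncountable $S\subseteq\omega_1$, every sequence $\langle P_\gamma:\gamma\in S\rangle$ in $F$ and every large $C$, there is $\delta<\omega_1$ with
$$F\vdash\bigvee_{\gamma\in S\cap\delta}\big(P_\gamma^{\,C\cap(\gamma,\delta)}\wedge W_{\gamma\delta}\big).\tag{2}$$

By (1), if (2) holds for $\delta$ then it holds for all larger $\delta$. When checking safety, we may shrink $S$ and $C$.

**Lemma 3.3.** *If $F$ is safe, no $y:\Omega\to2^{<\omega}$ has $[t_\gamma\subseteq y]\in F$ for all $\gamma$.*

*Proof.* For $P_\gamma=[t_\gamma\subseteq y]$, the join in (2) is disjoint from $P_\delta$. ∎

**Lemma 3.4** (CH). *For a suitable choice of $t$, there is a safe base.*

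*Proof.* Let $\mathcal E$ be a nonprincipal ultrafilter on $\omega$. The tree $\prod_n2^{\le n}/\mathcal E$ is $\aleph_1$-saturated and has size $\aleph_1$. Recursively choose functions $\tau_\gamma$ representing an increasing chain. Keep each $\tau_\gamma$ infinitely far from the top level, and make it not lie below the $\gamma$th node of the tree. The chain then has no upper bound.

Let $\ell:\Omega\to\omega$ have uncountable fibres. Put $t_\gamma=\tau_\gamma\circ\ell$ and $F=\{\ell^{-1}X:X\in\mathcal E\}$.

Suppose $X_\gamma\in\mathcal E$ for $\gamma\in S$. The sets $E_n=\{\tau_\gamma(n):\gamma\in S,\ n\in X_\gamma\}$ are finite, so all their elements are obtained from indices below some $\delta_0$. Let $y(n)$ be the longest member of $E_n$ comparable with all its members, or the empty sequence if there is none. Choose $\delta\in S\setminus\delta_0$ with $\tau_\delta\not\subseteq y$ modulo $\mathcal E$. If $n\in X_\delta$ and $\tau_\delta(n)\not\subseteq y(n)$, then $\tau_\delta(n)$ is incomparable with some member of $E_n$. This gives (2). ∎

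**Lemma 3.5.** *Let $B\ne\emptyset$, and let $\mathcal Q$ be a family of at most $\aleph_1$ relations $Q\subseteq\Omega\times B$ with uncountable domains. Some $g:\Omega\to B$ meets every $Q\in\mathcal Q$ in an uncountable set.*

*Proof.* List each relation $\aleph_1$ times, and use a fresh point of its domain at each step. ∎

For a countable set $B$, codes $\langle P_b:b\in B\rangle$ of a common width, and $g:\Omega\to B$, define the *mixture*
$$P_g=\bigvee_{b\in B}([g=b]\wedge P_b).$$

**Lemma 3.6** (CH). *Let $F$ be safe.*

(a) *If $F\vdash\bigvee_{b\in B}P_b$, then for some $g$ there is a safe base containing $F\cup\{P_g\}$.*

(b) *There are $\nu:\Omega\to\omega$ and a safe base $F'\supseteq F$ such that $F'\vdash P_\nu$ whenever $\langle P_n:n<\omega\rangle$ has a common width and $P_n\in F$ for all but finitely many $n$.*

*Proof.* (a) For $Q\in F$ and finite $s$, consider the relation $\{(x,b):x\in Q(s)\cap P_b(s)\}$. Apply Lemma 3.5 to those with uncountable domain. Then every $Q\wedge P_g$ is non-null. The base generated by $F$ and $P_g$ is safe, because $(Q\wedge P_g)^v\ge Q^v\wedge P_g$.

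(b) Using CH, enlarge $F$ without changing its consequences, so that it contains every join of the form (2) that it implies, for members $P_\gamma$ of a common width. This takes $\omega_1$ closure steps and preserves safety. By Lemma 3.5, choose $\nu$ so that $[\nu=n]\cap P(s)$ is uncountable whenever $n<\omega$, $P\in F$, $s$ is finite and $P(s)$ is uncountable.

Let $F'$ consist of the mixtures $P_\nu$ of sequences of a common width that are empty below some $n_0$ and lie in $F$ from $n_0$ on. By CH, this is a base containing $F$. Given uncountably many such sequences, we may assume they share their width and $n_0$. Apply safety in each coordinate $n\ge n_0$, and take one $\delta$ that works for all $n$. The resulting joins lie in $F$ and have a common width. Their mixture is the required join (2). ∎

## 4. Realizing an NSOP₂ type

Let $K$ be a transitive model and $F\in K$ a base. Call $F'$ *complete over* $(K,F)$ if:

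- it contains $X$ or $\Omega\setminus X$ for every $X\in\mathcal P(\Omega)\cap K$;
- it contains every code $P\in K$ with $F\vdash P$.

**Definition 4.1.** A safe base $F$ is *rich over* $K_0$ if there are increasing sequences of transitive models $K_\xi\ni\omega_1,t$ of ZFC, each of size $\aleph_1$, and of bases $F_\xi\in K_\xi$, for $\xi<\omega_1$, such that $F=\bigcup F_\xi$ and the following hold for $K=\bigcup K_\xi$.

- **(R1)** $K$ is closed under countable sequences.
- **(R2)** $F_{\xi+1}$ is complete over $(K_\xi,F_\xi)$.
- **(R3)** If $B\subseteq\omega_1$ is countable, the codes $P_b\in K$ have a common width, and $F\vdash\bigvee_{b\in B}P_b$, then $P_g\in F$ for some $g\in K$.
- **(R4)** For each $\xi$ there is $\nu:\Omega\to\omega$ in $K$ such that $F\vdash P_\nu$ whenever $\langle P_n\rangle\in K_\xi$ has a common width and $P_n\in F_\xi$ for all but finitely many $n$.

**Proposition 4.2.** *Let $F$ be rich over $K_0$, and let $\mathfrak A\in K_0$ be a structure with NSOP₂ theory. Let $\Delta\in K_0$ be a set of formulas $\varphi(y,e)$, closed under conjunction, whose parameters $e$ are functions from $\Omega$ to tuples in $\mathfrak A$. Suppose $[\exists y\,\varphi(y,e)]\in F$ for each of them.*

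*Then there are $a:\Omega\to\mathfrak A$ and a safe base $F'\supseteq F$ containing $[\varphi(a,e)]$ for all $\varphi(y,e)\in\Delta$.*

*Proof.* By (R2), the constant codes in $F$ form an ultrafilter on $\mathcal P(\Omega)\cap K$. Let $\mathcal M$ be the ultrapower of $\mathfrak A$ formed from the functions in $K$. Let $\mathcal M_\xi\prec\mathcal M$ be the part represented in $K_\xi$. Łoś's theorem holds because each $K_\xi$ satisfies choice. We write $e$ also for its class in $\mathcal M$.

*Step 1: enlarging the type.* A *task* consists of a formula $\varphi(y,z)$ and a sequence $\langle(Q_\gamma,e_\gamma):\gamma\in B\rangle\in K$. Here $B\subseteq\omega_1$ is countable, the $Q_\gamma$ are codes of a common width, and the $e_\gamma$ are parameters for $\varphi$. A *solution* is a function $g:\Omega\to B$ in $K$ with $Q_g\in F$. Put $e_g(x)=e_{g(x)}(x)$.

Enumerate the $\aleph_1$ tasks, and build a continuous increasing sequence of consistent types $\Delta_\xi$ with $\Delta_0=\Delta\cup\{y=y\}$. At step $\xi$, add one formula $\varphi(y,e_g)$, for a solution $g$ of the $\xi$th task, if this can be done consistently. Let $\Delta^+$ be the union, closed under conjunction.

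For $P\in F$, finite $s$ and $\varphi(y,e)\in\Delta^+$, consider the relation
$$\{(x,c):x\in P(s),\ \mathfrak A\models\varphi(c,e(x))\}.$$
Obtain $a$ by applying Lemma 3.5 to those with uncountable domain. Since $P\wedge[\exists y\,\varphi(y,e)]\in F$, the code $P\wedge[\varphi(a,e)]$ is non-null. These codes form a base $F'$. It remains to show that $F'$ is safe.

*Step 2: reduction to one task.* Consider a large $C$ and codes $P_\gamma\wedge[\varphi(a,e_\gamma)]\in F'$ for $\gamma$ in an uncountable set $S$. After shrinking $S$, we may assume that $\varphi$ and the width of $P_\gamma$ do not depend on $\gamma$.

Let $b$ realize $\Delta^+$ in an elementary extension of $\mathcal M$. Take a countable $\mathfrak N\prec H(\chi)$, with $\chi$ large, containing all these objects and $\operatorname{tp}(b/\mathcal M)$. Put $\delta=\mathfrak N\cap\omega_1$ and $\mathcal N=\mathfrak N\cap\mathcal M$. By elementarity, $\mathcal N\prec\mathcal M$ and $\operatorname{tp}(\mathcal M/\mathcal Nb)$ is finitely satisfiable in $\mathcal N$.

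For $\gamma\in S\cap\delta$ put
$$Q_\gamma=P_\gamma^{\,C\cap(\gamma,\delta)}\wedge W_{\gamma\delta}.$$
By (R1), $\varphi$ and $\langle(Q_\gamma,e_\gamma):\gamma\in S\cap\delta\rangle$ form a task, say the $\xi$th. If a solution $g$ was used at step $\xi$, then $F'$ contains
$$Q_g\wedge[\varphi(a,e_g)]\ \le\bigvee_{\gamma\in S\cap\delta}\big(Q_\gamma\wedge[\varphi(a,e_\gamma)]\big),$$
which proves (2). So it suffices to find a solution $g$ with $\Delta_\xi\cup\{\varphi(y,e_g)\}$ consistent.

*Step 3: approximate solutions.* Fix $\gamma^*\in S\setminus\delta$. Let $\psi_0,\psi_1,\dots$ be successively stronger formulas generating $\operatorname{tp}(e_{\gamma^*}/\mathcal N)$, with parameters represented in $\mathfrak N$. The set
$$S_n=\{\gamma\in S:\mathcal M\models\psi_n(e_\gamma)\}$$
belongs to $\mathfrak N$ and contains $\gamma^*$, so it is uncountable.

Apply safety of $F$ to $C$ and $\langle P_\gamma\wedge[\psi_n(e_\gamma)]:\gamma\in S_n\rangle$. Then apply (R3) to the resulting join. This gives $\delta_n$ and $g_n:\Omega\to S_n\cap\delta_n$, which we may choose in $\mathfrak N$. The corresponding mixture lies in $F$ and is below $[\psi_n(e_{g_n})]$. By (1), its meet with $R_{\delta_n\delta}$ is below $Q_{g_n}$. Using (R2), we obtain
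$$Q_{g_n}\in F,\qquad e_{g_n}\in\mathcal N,\qquad \mathcal M\models\psi_n(e_{g_n}).$$

*Step 4: passing to a nonstandard index.* Choose $\zeta$ such that $F_\zeta$ contains every $Q_{g_n}$, and $K_\zeta$ contains the parameters of $\Delta_\xi$, the elements of $K\cap\mathfrak N$, and the sequence $\langle(Q_{g_n},e_{g_n}):n<\omega\rangle$. Let $\nu$ witness (R4) for $\zeta+1$, and put $g(x)=g_{\nu(x)}(x)$.

The code $Q_g$ is the mixture of the $Q_{g_n}$ by $\nu$, so $g$ is a solution. By (R2) and (R4), any formula over $\mathcal M_\zeta$ that holds of almost all $e_{g_n}$ also holds of $e_g$. Hence $e_g\equiv_{\mathcal N}e_{\gamma^*}$, and $\operatorname{tp}(e_g/\mathcal M_\zeta)$ is finitely satisfiable in $\mathcal N$. By Fact 2.2, $\varphi(y,e_g)$ is consistent with $\operatorname{tp}(b/\mathcal M_\zeta)\supseteq\Delta_\xi$. ∎

## 5. Tests

We next extract from safety a property that can be carried through generic ultrapowers.

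A *test* $\theta$ is a set of triples $(u,v,x)$, where $x\in\Omega$, the sets $u,v\subseteq\omega_1$ are finite, $v$ lies above $u$, and $|u\cup v|$ is bounded. A test acts on codes by
$$\theta(A)(s)=\{x:\text{for some }(u,v,x)\in\theta,\ \ u\cup v\subseteq s\text{ and }x\in A(s_{>u})\}.$$
The action is monotone and commutes with joins. It commutes with meets with constant codes, and it satisfies $\theta(A)\le A$. We use three constructions.

- **Codes.** A code $P$ of width $w$ is identified with the test $\{(\emptyset,v,x):|v|\le w,\ x\in P(v)\}$. It acts by $A\mapsto P\wedge A$.
- **Composites.** The test $\theta\theta'$ acts by $A\mapsto\theta(\theta'(A))$. To obtain its triples, take $(u,v,x)\in\theta$ and $(u',v',x)\in\theta'$ with $u'\cup v'$ above $u$, and cut $u\cup v\cup u'\cup v'$ just above $u\cup u'$.
- **Sums.** For tests with a common bound, $\sum_{\gamma\in S}\theta_\gamma$ consists of the triples $(\{\gamma\}\cup u,v,x)$ with $\gamma\in S$, $(u,v,x)\in\theta_\gamma$ and $u\cup v$ above $\gamma$. It acts by $A\mapsto\sum_{\gamma\in S}\theta_\gamma(A)$.

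A *family* is a sequence $f=\langle\rho_\eta:\eta\in S\rangle$ of tests with a common bound, where $S$ is positive. Put
$$D_\gamma(f)=\sum_{\eta\in S}W_{\gamma\eta}\,\rho_\eta .$$
Let $\mathcal C(F)$ be the least set of tests that contains $F$, is closed under composition, and contains
$$\sum_{\gamma\in S}\theta_\gamma\,D_\gamma(f_1)\cdots D_\gamma(f_n)\tag{3}$$
whenever $n\ge0$ and $\langle\theta_\gamma:\gamma\in S\rangle,f_1,\dots,f_n$ are families of its members.

**Lemma 5.1.** *If $F$ is safe, $\theta\in\mathcal C(F)$ and $Q\in F$, then $\theta(Q)$ is non-null.*

*Proof.* Call $\theta$ *dense* if for every large $C$ there are $\beta<\omega_1$ and $P\in F$ such that
$$P(s)\cap A(s)\subseteq\theta(A)\big((C\cap\beta)\cup s\big)\tag{4}$$
for all codes $A$ and all $s\subseteq\omega_1\setminus\beta$. Note that $\beta$ may always be increased. Density gives the conclusion, because $(P\wedge Q)(s)$ is uncountable for some finite $s\subseteq C\setminus\beta$. We show by induction that every member of $\mathcal C(F)$ is dense.

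Members of $F$ are dense. For composition, let $(\beta,P)$ work for $\theta$ and $C$, and let $(\beta',P')$ work for $\theta'$ and $C\setminus\beta$, with $\beta'\ge\beta$. Then $(\beta',P\wedge P')$ works for $\theta\theta'$ and $C$. The sum of a family of dense tests is also dense: use one index $\eta\in C$, with a witness for $C\setminus(\eta+1)$.

Now consider (3) and a large $C$. For each $\gamma\in S\cap C$, let $(\beta_\gamma,P_\gamma)$ work for $\theta_\gamma$ and $C\setminus(\gamma+1)$, with $\beta_\gamma>\gamma$. Choose a large $C'\subseteq C$ whose elements are closed under $\gamma\mapsto\beta_\gamma$. By safety, there are $\delta$ and $Z\in F$ with
$$Z\le\bigvee_{\gamma\in S\cap C\cap\delta}\big(P_\gamma^{\,C'\cap(\gamma,\delta)}\wedge W_{\gamma\delta}\big).$$
Let $\beta\ge\delta$ bound the $\beta_\gamma$ with $\gamma<\delta$. Write $f_i=\langle\rho^i_\eta:\eta\in S_i\rangle$, and put
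$$E_i=\sum_{\eta\in S_i\setminus\delta}R_{\delta\eta}\,\rho^i_\eta .$$
The test $E_1\cdots E_n$ is dense by the preceding paragraph. Let $(\beta',P')$ work for it and $C\setminus\beta$, with $\beta'\ge\beta$. We claim that $(\beta',Z\wedge P')$ works for (3).

Let $s\subseteq\omega_1\setminus\beta'$ and $x\in(Z\wedge P'\wedge A)(s)$. By the choice of $Z$, there is $\gamma\in S\cap C\cap\delta$ with
$$x\in W_{\gamma\delta}\cap P_\gamma(s'),\qquad\text{where }s'=(C\cap[\beta_\gamma,\beta'))\cup s.$$
Also $x\in E_1\cdots E_n(A)(s')$. By (1), every triple of $E_i$ with last coordinate $x$ is a triple of $D_\gamma(f_i)$. Hence $x\in D_\gamma(f_1)\cdots D_\gamma(f_n)(A)(s')$. Applying (4) for $\theta_\gamma$ gives
$$x\in\theta_\gamma D_\gamma(f_1)\cdots D_\gamma(f_n)(A)\big((C\cap(\gamma,\beta'))\cup s\big).$$
Since $\gamma\in S\cap C$, the claim follows. ∎

**Lemma 5.2.** *Let $D$ be a test in which every triple has $u\neq\emptyset$, and let $X$ be a code of width less than $m$. If $X\wedge D^m(A)$ is non-null, then the set of finite $v$ for which $D(X^v\wedge A)$ is non-null is positive.*

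*Proof.* Suppose not. By normality, there is a large $C$ such that $D(X^v\wedge A)(s_{>v})$ is countable for all finite $v,s\subseteq C$.

Let $s\subseteq C$ be finite and let $x\in X(s)\cap D^m(A)(s)$. There are triples $(u_i,v_i,x)\in D$ for $1\le i\le m$, with $u_i\cup v_i\subseteq s$, each $u_{i+1}$ above $u_i$, and $x\in A(s_{>u_m})$. There is also $r\subseteq s$ with $|r|<m$ and $x\in X(r)$.

Some interval $[\min u_i,\max u_i]$ misses $r$. Let $v$ be the part of $r$ below this interval. Then $x\in(X^v\wedge A)(s_{>u_i})$, so $x\in D(X^v\wedge A)(s_{>v})$. There are only finitely many $v\subseteq s$, so $X(s)\cap D^m(A)(s)$ is countable. Thus $X\wedge D^m(A)$ is null, a contradiction. ∎

## 6. Conditions and states

### Conditions

A *condition* is a tuple $p=(M,I,t,F,h)$ with the following properties.

1. $(M,I)$ is an iterable pair, and $M$ satisfies that $F$ is a safe base for $I$ and $t$.
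2. $h\in M$ is a function on a set of tuples $q=(M_q,I_q,t_q,F_q,h_q)\in\mathrm{HC}^M$.
3. Each $h(q)$ is an iteration of $(M_q,I_q)$ of length $\omega_1^M$, and its map $j=j_{qp}$ satisfies
$$j(I_q)=I\cap j(M_q),\qquad j(t_q)=t,\qquad j(F_q)\subseteq F,\qquad j(h_q)\subseteq h.$$

Put $p<q$ if $q\in\operatorname{dom}h_p$. The last inclusion makes this relation transitive and makes the maps $j_{qp}$ commute. Call the resulting forcing $\mathbb P$. By Lemma 3.4, every iterable pair carries a condition with $h=\emptyset$. Countable iterates of conditions are conditions.

**Lemma 6.1.** *If $(M,I)$ is iterable, no iterate $M'$ has $(M,I)\in\mathrm{HC}^{M'}$.*

*Proof.* Otherwise some iterate contains a real $z$ coding $(M,I)$. Take the least length $\alpha$ of an iteration whose last model contains $z$, and such a model $M'$ of least height. Then $\alpha$ is a successor, so $\alpha<\omega_1^{M'}$. By $\Sigma^1_1$ absoluteness, $M'$ contains another such iteration, contradicting minimality. ∎

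### Systems

A *system* is a sequence of conditions $p_k=(M_k,I_k,t,F_k,h_k)$, for $k<\omega$, of one of two kinds.

- It is *constant* if all the $p_k$ are equal.
- It is a *limit system* if there are conditions $q_k$ such that $p_{k+1}<q_k$ and $p_k$ is the last iterate of $q_k$ in $h_{k+1}(q_k)$.

A decreasing sequence $q_0>q_1>\cdots$ yields a limit system: let $p_k$ be the direct limit of the iteration $\bigcup_{l>k}h_{q_l}(q_k)$.

For a system, put
$$H=\bigcup_kM_k,\qquad F=\bigcup_kF_k,\qquad \mathcal C_k=\mathcal C(F_k)^{M_k},\qquad\mathcal C=\bigcup_k\mathcal C_k .$$
All the $M_k$ have the same $\omega_1$, say $\delta$. By Lemma 3.1 they agree on positivity and nullity. By induction on the generation of tests, $\mathcal C_k\subseteq\mathcal C_{k+1}$. A *family of the system* is a family in $H$ whose values lie in a single $\mathcal C_k$.

Let $G$ be a sufficiently generic filter on the positive subsets of $\delta$ in $H$. Then $G$ is an ultrafilter, normal for functions in $H$. In the constant case we also require it to be $M_0$-generic. Form the ultrapower $j:H\to H'$ using the functions in $H$. The map $j$ is elementary from each $M_k$ to its image.

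**Lemma 6.2.** *The image of a system under such an ultrapower, or under a countable iteration of them, is a system of the same kind.*

*Proof.* This is the standard argument of [W, L]. Only well-foundedness for limit systems needs proof.

In $M_{k+1}$, write $h_{k+1}(q_k)$ as $\langle N_\alpha,i_{\alpha\beta}\rangle$, and let $o(\alpha)$ be the height of $N_\alpha$. The models $N_\alpha$ and $N_{\alpha+1}$ have the same height. So every $f:\delta\to\delta$ in $M_k$ is below $o$ on a club of $M_{k+1}$.

If $g<o$ modulo $G$, normality makes $i_{\alpha\delta}(g(\alpha))$ constant on a set in $G$. This embeds the predecessors of $[o]$ into the ordinals of $M_k$. Hence $j(\delta)$ is well-founded. The image of $M_k$ is therefore an iterate of $M_{q_k}$ along an ordinal, and so it is well-founded.

At a limit stage, the image of $\delta$ is the supremum of the critical points, and the same conclusion follows. ∎

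### States

A *promise* for a system is a set $\mathcal A\subseteq H$ of codes of a common width. It need not belong to $H$. It represents the commitment to put its join into a later base.

A promise $\mathcal A$ is *unblocked* if, for every $\theta\in\mathcal C$, some $A\in\mathcal A$ has $\theta(A)$ non-null. In particular, it then has a non-null member. Write
$$\mathcal A\wedge\mathcal B=\{A\wedge B:A\in\mathcal A,\ B\in\mathcal B\},\qquad\theta[\mathcal A]=\{\theta(A):A\in\mathcal A\}.$$
Say that $\mathcal A$ *refines* $\mathcal B$ if each member of $\mathcal A$ is below a member of $\mathcal B$. A promise refined by an unblocked promise is unblocked.

A *state* is a system together with a countable set $\Gamma$ of unblocked promises that is closed under $\wedge$ and contains $\{P\}$ for every $P\in F$. By Lemma 5.1, these singletons alone form a state, the *plain* state of the system.

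Every state can be enlarged to a *full* state, meaning one to which no further singleton can be added. A full state contains $\{P\}$ whenever $P\in H$ and $F\vdash P$. It also contains $\{X\}$ or $\{\Omega\setminus X\}$ for each $X\subseteq\Omega$ in $H$. Indeed,
$$\theta\theta'(A\wedge A')\le\theta(A\wedge X)\vee\theta'\big(A'\wedge(\Omega\setminus X)\big),$$
so obstructions to both choices would block a member of $\Gamma$.

A *successor* of a state is a state on an ultrapower $j:H\to H'$ whose set $\Gamma'$ contains $j''\mathcal A$ for every $\mathcal A\in\Gamma$.

A state is *prepared* if, for every family $f$ of the system and every $\mathcal A\in\Gamma$, there is $\gamma<\delta$ such that $D_\gamma(f)^m[\mathcal A]\in\Gamma$ for all $m$.

**Lemma 6.3.** *Consider a state and a positive set $B\subseteq\delta$ in $H$.*

**(D)** *There is a successor, formed with $B\in G$, in which $D_\delta(jf)^m[j''\mathcal A]\in\Gamma'$ for all families $f$ of the system, all $\mathcal A\in\Gamma$ and all $m$.*

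**(Z)** *Suppose the state is prepared, and the following are given, not necessarily in $H$:*

- *an unbounded set $S\subseteq\delta$;*
- *promises $\mathcal X_\gamma\in\Gamma$, for $\gamma\in S$, of a common width;*
- *a set $c\subseteq\delta$ having a subset in every positive $E\subseteq[\delta]^{<\omega}$ of $H$.*

*Then there is a successor, formed with $B\in G$, in which $\Gamma'$ contains*
$$\mathcal Z=\{\,j(X)^v\wedge W_{\gamma\delta}:\ \gamma\in S,\ X\in\mathcal X_\gamma,\ v\subseteq c\setminus(\gamma+1)\text{ finite}\,\}.$$

*Proof.* Let $F'$ and $\mathcal C'$ belong to the ultrapower system. Generate $\Gamma'$ from the required promises and the singletons from $F'$. The class $\mathcal C'$ is closed under composition with members of $F'$, so those singletons can be ignored when checking unblockedness.

Every test in $\mathcal C'$ is represented by a family $\langle\theta_\eta:\eta<\delta\rangle$ of the original system. There are countably many such families. For each, we describe countably many dense sets for $G$ to meet below $B$.

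*(D).* Each finite meet of the generating promises is refined by one of the form
$$D_\delta(jf_1)\cdots D_\delta(jf_n)[j''\mathcal A].$$
Fix $f_1,\dots,f_n$ and $\mathcal A$, and let $B'$ be positive. The test
$$\sum_{\eta\in B'}\theta_\eta D_\eta(f_1)\cdots D_\eta(f_n)$$
belongs to $\mathcal C$, so it is non-null on some $A\in\mathcal A$. By Lemma 3.1(a), the set of $\eta\in B'$ for which $\theta_\eta D_\eta(f_1)\cdots D_\eta(f_n)(A)$ is non-null is positive. By Łoś's theorem, putting this set in $G$ meets the requirement.

*(Z).* It suffices to make each $\mathcal Z\wedge j''\mathcal A$ unblocked. Fix $\mathcal A\in\Gamma$, let $B'$ be positive, and put $f=\langle\theta_\eta:\eta\in B'\rangle$. Let $\gamma_0$ witness preparedness for $f$ and $\mathcal A$. Choose $\gamma\in S\setminus\gamma_0$, and choose $m$ greater than the width of $\mathcal X_\gamma$.

The promise $\mathcal X_\gamma\wedge\{R_{\gamma_0\gamma}\}\wedge D_{\gamma_0}(f)^m[\mathcal A]$ lies in $\Gamma$. So it has a non-null member
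$$X\wedge R_{\gamma_0\gamma}\wedge D_{\gamma_0}(f)^m(A).$$
By Lemma 5.2 and the hypothesis on $c$, there is a finite $v\subseteq c\setminus(\gamma+1)$ such that $D_{\gamma_0}(f)(X^v\wedge R_{\gamma_0\gamma}\wedge A)$ is non-null.

By (1), $W_{\gamma_0\eta}\cap R_{\gamma_0\gamma}\subseteq W_{\gamma\eta}$. Lemma 3.1(a) now shows that $\theta_\eta(X^v\wedge W_{\gamma\eta}\wedge A)$ is non-null for a positive set of $\eta\in B'$. Putting this set in $G$ meets the requirement. ∎

## 7. Constructions of length ω₁

From now on, assume AD and $V=L(\mathbb R)$. Then DC holds, by a theorem of Kechris.

**Lemma 7.1 (absorption).** *For every state and every $z\in\mathrm{HC}$, there are a condition $q$ and an iteration $\pi\in M_q$ of the system, of length $\omega_1^{M_q}$, such that $z$ and the state lie in $\mathrm{HC}^{M_q}$ and, for all $k$:*

(i) *$\pi(t)=t_q$, $\ \pi(I_k)=I_q\cap\pi(M_k)$ and $\pi(h_k)\subseteq h_q$;*

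(ii) *$\bigvee\pi''\mathcal A\in F_q$ for every $\mathcal A\in\Gamma$;*

(iii) *$F_q$ is complete over $(\pi(M_k),\pi(F_k))$.*

*Suppose also that the system is constant, and that its condition is obtained from a condition $p$ by a countable, possibly trivial, iteration $i$ followed by an enlargement of the base. Then we can arrange that*

(iv) *$q<p$ and $j_{pq}=\pi\circ i$.*

*Proof.* By Fact 2.3, take an iterable pair $(N,J)$ in which all the data are hereditarily countable. Work in $N$.

Partition $\omega_1$ into $J$-positive sets $S_{\xi,n}$, for $\xi<\omega_1$ and $n<\omega$. Fix a $\diamondsuit$-sequence guessing triples $(S,e,C)$, where $S,C\subseteq\omega_1$ and $e:S\to\omega_1\times\omega$.

Starting with the given state, we build states $\sigma_\xi$ and commuting maps $\pi_{\xi\eta}:H_\xi\to H_\eta$. On reaching $\sigma_\xi$, enumerate its promises as $\mathcal A_{\xi,n}$ and its positive sets of ordinals as $B_{\xi,n}$, for $n<\omega$. At stage $\eta$, apply Lemma 6.3 according to two rules.

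1. If $\eta\in S_{\xi,n}$ with $\xi\le\eta$, use $B=\pi_{\xi\eta}(B_{\xi,n})$. Otherwise $B$ is arbitrary.
2. Suppose $\eta$ is a limit and $\omega_1^{H_\eta}=\eta$. Let $(S,e,c)$ be the guess at $\eta$, and let $\mathcal X_\gamma$ be the pointwise image of $\mathcal A_{e(\gamma)}$ in $H_\eta$. If the hypotheses of (Z) hold, use (Z). In every other case use (D).

Let $\sigma_{\eta+1}$ be a full enlargement of this successor. At limits take direct limits. Promises remain unblocked there, because every test comes from an earlier stage. Every limit state is prepared, because each of its families and promises comes from a successor stage, where (D) was used.

Let $\pi_\xi:H_\xi\to H_*$ be the maps into the transitive direct limit at $\omega_1$. For $\mathcal A\in\Gamma_\xi$, put $\mathcal A^*=\bigvee\pi_\xi''\mathcal A$. Let $F_*$ be the set of all these codes.

*The ideal of $H_*$ is $J\cap H_*$.* For club many $\eta$ we have $\omega_1^{H_\eta}=\eta$. For such $\eta$, the ordinal $\eta$ belongs to $\pi_\eta(B)$ exactly when $B$ is in the filter used at stage $\eta$. So the image of a large set contains a club. By rule 1, the image of $B_{\xi,n}$ contains $S_{\xi,n}$ modulo a nonstationary set.

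*$F_*$ is a base.* Each $\mathcal A^*$ is non-null by Lemma 3.1(b). Closure under meets follows from distributivity. Each $R_{\gamma\delta}$ with $\gamma\le\delta$ comes from the base at some stage.

*$F_*$ is safe.* Consider a $J$-large set $C$ and codes $P_\gamma=\mathcal A_{e(\gamma)}^*$ for $\gamma$ in an uncountable set $S$. Shrink $S$ so that these promises have a common width. Every positive $E\subseteq[\omega_1]^{<\omega}$ in $H_*$ is $J$-positive, and so contains a subset of $C$. Hence, for club many $\delta$:

- $\omega_1^{H_\delta}=\delta$;
- $S\cap\delta$ is unbounded in $\delta$, and $e$ maps it into $\delta\times\omega$;
- every positive $E\subseteq[\delta]^{<\omega}$ in $H_\delta$ contains a subset of $C\cap\delta$.

The guess is correct at some such $\delta$. There (Z) was used, so $F_*$ contains
$$\mathcal Z^*=\bigvee_{\gamma\in S\cap\delta}\big(P_\gamma^{\,C\cap(\gamma,\delta)}\wedge W_{\gamma\delta}\big).$$

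Put $\pi=\pi_0$ and $q=(N,J,\pi(t),F_*,\bigcup_k\pi(h_k))$. This is a condition satisfying (i) and (ii). Fullness of the successor states gives (iii). For (iv), add $p$ and the composite iteration to the history. By Lemma 6.1, $p$ is not already in its domain. ∎

**Corollary 7.2.** *The forcing $\mathbb P$ is $\sigma$-closed. If $p$ is a condition and $F'\supseteq F_p$ is a safe base in $M_p$, then some $q<p$ has $F_q$ complete over $(j_{pq}(M_p),j_{pq}(F'))$. We may also put any given element of HC into $\mathrm{HC}^{M_q}$.*

*Proof.* For $\sigma$-closure, absorb the plain state of the limit system of a decreasing sequence. For the rest, absorb the plain state of $p$ with $F_p$ replaced by $F'$, using (iv). ∎

**Lemma 7.3.** *Let $(N,J)$ be an iterable pair with $\mathrm{HC}^N\prec\mathrm{HC}$, and let $p\in\mathrm{HC}^N$ be a condition. In $N$, let $\Phi$ assign to each countable decreasing sequence $\bar q$ of conditions, and each lower bound $q$, a condition $\Phi(\bar q,q)\le q$.*

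*Then there are a decreasing sequence $\bar q=\langle q_\xi:\xi<\omega_1^N\rangle\in N$ below $p$, and a lower bound $r$ with pair $(N,J)$, such that:*

- *each $q_\xi$ equals $\Phi(\bar q{\restriction}\xi,q)$ for some $q$ strictly below $p$ and all earlier terms;*
- *$F_{q_{\xi+1}}$ is complete over the image of $(M_{q_\xi},F_{q_\xi})$;*
- *$F_r=\bigcup_\xi j_{q_\xi r}(F_{q_\xi})$.*

*Proof.* Lemma 7.1 is a statement about HC, so it holds in $N$. In $N$, repeat its construction from the plain state of $p$, with the same two rules and one change.

At stage $\eta$, first form the successor $j:H_\eta\to H'$ as before. Absorb it into a condition $q$ by a map $\pi$. Clause (iv) for constant systems, and clause (i) for limit systems, put $q$ below $p$ and all earlier conditions. Set $q_\eta=\Phi(\bar q{\restriction}\eta,q)$. Let $\sigma_{\eta+1}$ be the plain state of $q_\eta$, and put
$$\pi_{\eta,\eta+1}=j_{q q_\eta}\circ\pi\circ j,$$
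where $j_{qq}$ is the identity.

Then $\pi_{\xi+1,\eta+1}=j_{q_\xi q_\eta}$. At a countable limit, the direct limit is the plain state of the limit system of any cofinal $\omega$-sequence of the $q_\xi$.

Every $\Gamma_\xi$ now consists of singletons. The promises produced by (D) are therefore singletons too, and (ii) puts their members into the next base. So limit states are again prepared. Clause (ii) also puts the join of each $\mathcal Z$ into the next base, and later maps commute with this countable join.

The three verifications in Lemma 7.1 therefore apply unchanged. They show that $F_*=\bigcup_\xi\pi_{\xi+1}(F_{q_\xi})$ is a safe base for $J$. Give $r$ this base and the history $\bigcup_\xi\pi_{\xi+1}(h_{q_\xi})$. ∎

**Corollary 7.4.** *Every condition $p$ has an extension $r$ such that, in $M_r$, the base $F_r$ is rich over a model containing $j_{pr}(M_p)$.*

*Proof.* Take $(N,J)$ from Fact 2.3 and apply Lemma 7.3. At stage $\xi$, let $\Phi$ use Corollary 7.2 to do three things.

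1. Make the $\xi$th element of $\mathrm{HC}^N$ hereditarily countable in the current model. This uses CH in $N$.
2. Apply Lemma 3.6(a), if it is applicable, to the image of one sequence of codes from an earlier model. Use bookkeeping to consider every such sequence unboundedly often.
3. Apply Lemma 3.6(b).

Put $K_\xi=j_{q_\xi r}(M_{q_\xi})$ and $F_\xi=j_{q_\xi r}(F_{q_\xi})$. Every element of $K$ is in the range of some $j_{q_\xi r}$. So (R2), (R3) and (R4) follow by elementarity from Lemma 7.3, item 2 and item 3, respectively.

For (R1), a countable sequence from $K$ is the pointwise image under some $j_{q_\xi r}$ of a sequence in $\mathrm{HC}^N$. By item 1, some later $K_\zeta$ contains that sequence. It also contains the map $j_{q_\xi r}$. ∎

## 8. The generic ultrafilter

Let $G\subseteq\mathbb P$ be generic over $L(\mathbb R)$. By $\sigma$-closure and DC, it does not change HC. For $p\in G$, the iterations $h_q(p)$ with $q\in G$ and $q<p$ combine into an iteration $j_{pG}$ of length $\omega_1$. Every element of $j_{pG}(M_p)$ is in the range of $j_{qG}$ for some $q\in G$.

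**Lemma 8.1.** *In $L(\mathbb R)[G]$, every function $\omega_1\to\mathrm{HC}$ is in the range of some $j_{rG}$ with $r\in G$. Moreover, $\mathrm{DC}_{\omega_1}$ holds.*

*Proof.* In $L(\mathbb R)$, let $Y\subseteq\mathrm{HC}$ be a set of triples $(\bar a,q,a)$ with $q\in\mathbb P$. Suppose that, for each countable sequence $\bar a$ from HC, the conditions occurring with $\bar a$ are dense. We claim that the range of some $j_{rG}$ contains a sequence $\langle a_\xi:\xi<\omega_1\rangle$ such that
$$\forall\xi<\omega_1\ \exists q\in G\quad(\langle a_\zeta:\zeta<\xi\rangle,q,a_\xi)\in Y.\tag{5}$$

Given $p$, apply Fact 2.3 to $Y$ and $p$ to obtain $(N,J)$. Lemma 7.3 gives $r<p$ and a sequence $\langle(q_\xi,a_\xi):\xi<\omega_1^N\rangle\in N$ obeying $Y$, with every $q_\xi\in\operatorname{dom}h_r$. Here $\Phi$ recovers the earlier $a_\zeta$ as least witnesses in a fixed well-order of $\mathrm{HC}^N$. By density, some such $r$ lies in $G$.

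For $r'<r$ in $G$, the image of this sequence under $j_{rr'}$ still obeys $Y$, by Fact 2.3. Its conditions lie in $\operatorname{dom}h_{r'}$, and hence in $G$. The union of these images gives (5).

For the first assertion, let $Y$ say that $q$ decides the next value of a given name to be $a$. For dependent choices of reals, let $Y$ say that $q$ forces $a$ to be a permitted next choice after $\bar a$. Every nonempty set in $L(\mathbb R)[G]$ is a surjective image of $\alpha\times\mathbb R$ for some ordinal $\alpha$. Choosing least ordinal coordinates reduces $\mathrm{DC}_{\omega_1}$ to the case of reals. ∎

**Proof of Theorem 1.1.** Force over $L(\mathbb R)[G]$ with sequences of reals of length less than $\omega_2$. By $\mathrm{DC}_{\omega_1}$, this adds no $\omega_1$-sequences. It well-orders $\mathbb R$, so the extension satisfies ZFC. Work there.

Let $t$ be the common value of $j_{pG}(t_p)$ for $p\in G$. Let $U$ consist of the constant codes in $\bigcup_{p\in G}j_{pG}(F_p)$. Its members are uncountable, and it is closed under intersections.

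By Lemma 8.1 and the completeness clause of Corollary 7.2, any $\aleph_1$ subsets of $\Omega$ are all decided by a single $j_{pG}(F_p)$. Consequently $U$ is an ultrafilter, and
$$\text{any }\aleph_1\text{ members of }U\text{ belong to a single }j_{pG}(F_p)\text{ with }p\in G.\tag{6}$$

*The chain has no upper bound.* Suppose $[t_\gamma\subseteq y]\in U$ for every $\gamma$. By Lemma 8.1 and (6), there is $p\in G$ such that $y\in j_{pG}(M_p)$ and all these sets lie in $j_{pG}(F_p)$. This contradicts Lemma 3.3 inside $j_{pG}(M_p)$. The $t_\gamma$ increase modulo $U$, so $(2^{<\omega},\subseteq)^\Omega/U$ is not $\aleph_2$-saturated. Thus $U$ is not good.

*NSOP₂ types are realized.* Let $\mathfrak A$ have NSOP₂ theory and universe contained in $\omega_1$. Let $\Delta$ be a type of size at most $\aleph_1$ over $\mathfrak A^\Omega/U$. Choose representatives for its parameters and close it under conjunction.

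By Lemma 8.1 and (6), there is $p\in G$ with $(\mathfrak A,\Delta)=j_{pG}(\mathfrak A_0,\Delta_0)$, such that $F_p$ contains $[\exists y\,\varphi(y,e)]$ for every $\varphi(y,e)\in\Delta_0$. By compactness, NSOP₂ is an arithmetical property of a theory, so it is absolute to all our models.

Below any extension of $p$, Corollary 7.4 gives a condition $r$ in whose model Proposition 4.2 applies to $j_{pr}(\mathfrak A_0,\Delta_0)$. We obtain $a\in M_r$ and a safe base $F'\supseteq F_r$. Corollary 7.2 then gives $q<r$ with $j_{rq}(F')\subseteq F_q$. By density, some such $q$ lies in $G$. By elementarity,
$$[\varphi(j_{rG}(a),e)]\in U\qquad\text{for all }\varphi(y,e)\in\Delta.$$
Hence $\mathfrak A^\Omega/U$ is $\aleph_2$-saturated.

*The ultrafilter is regular.* Start with an edgeless graph on vertices $v_\xi$, for $\xi<\omega_1$. In each of $\omega$ rounds, add for every finite set of existing vertices a new vertex adjacent to exactly that set. The result is a model $\mathfrak A$ of the theory of the random graph in which each vertex is adjacent to only finitely many $v_\xi$. This theory is NSOP₂, so some $a:\Omega\to\mathfrak A$ is adjacent to every $v_\xi$ modulo $U$. The sets $[a\text{ is adjacent to }v_\xi]$ witness that $U$ is regular.

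Therefore $U$ saturates every NSOP₂ theory. Since $U$ is not good, Fact 2.1 shows that it saturates no theory with SOP₂. ∎

**Proof of Corollary 1.2.** If AD holds, it holds in $L(\mathbb R)$. In the model of Theorem 1.1, the ultrafilter $U$ shows that every NSOP₂ theory is non-maximal, and Fact 2.1 shows that every other theory is maximal. The theory $T^*_{\rm feq}$ is NSOP₁ [CR], hence NSOP₂. So $U$ saturates it, and $U$ is good for equality by [Ma]. ∎
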